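\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\def\fE{\mathcal{E}}
\def\fH{\mathcal{H}}
\def\fK{\mathcal{K}}
\def\fR{\mathcal{R}}
\def\fT{\mathcal{T}}
\def\Cee{\mathbb{C}}
\def\Zee{\mathbb{Z}}
\def\Prob{\mathbb{P}}
\def\Sh{\mathrm{Sh}}
\def\Re{\mathrm{Re}\,}
\def\ip#1#2{\langle #1|#2\rangle}

\begin{document}

\title[A discrete Howe--Moore group]{The reduced Eberlein compactification and a discrete Howe--Moore group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spronk and Stokke proved that a locally compact group with a non-trivial finite dimensional unitary representation is amenable exactly when its reduced and full Eberlein compactifications coincide. We show that a group violating this characterisation must also have all of its proper open subgroups amenable. Our main result is that a discrete group can violate it: every non-cyclic torsion-free hyperbolic group has an infinite simple quotient with the Howe--Moore property. In particular, there is an infinite discrete Kazhdan group whose Eberlein compactification is its one-point compactification. All ergodic probability-preserving actions of this group are mixing, and it contains no infinite Sidon set.
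\end{abstract}

\maketitle

\section{Preliminaries}

\subsection{Introduction}
Let $G$ be a locally compact group. The uniform closures $\fE(G)$ and $\fE_r(G)$ of its Fourier--Stieltjes algebra and its reduced Fourier--Stieltjes algebra determine semigroup compactifications $G^\fE$ and $G^{\fE_r}$. Spronk and Stokke \cite[Theo.\ 3.13]{SS} proved that $G$ is amenable if and only if $1\in\fE_r(G)$. When $G$ has a non-trivial irreducible representation of finite dimension, they also proved that
\begin{equation}\label{eq:char}
G\text{ is amenable}\quad\Longleftrightarrow\quad G^{\fE_r}\cong G^\fE
\end{equation}
as compactifications. Some hypothesis is needed, for they point out that both sides are the one-point compactification when $G=\mathrm{SL}_2(\mathbb{R})$. We first narrow the class of possible exceptions.

\begin{theorem}\label{theo:amen}
Suppose that $G$ is non-amenable and $G^{\fE_r}\cong G^\fE$. Let $\pi$ be a unitary representation without non-zero invariant vectors, and $H$ a closed non-amenable subgroup. Then $\pi|_H$ has no non-zero finite dimensional subrepresentation. In particular, every finite dimensional unitary representation of $G$ is trivial, and every proper open subgroup of $G$ is amenable.
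\end{theorem}

Thus \eqref{eq:char} holds for each discrete group which is not finitely generated, or which contains a non-abelian free group, whatever its finite dimensional representations. One would like to have \eqref{eq:char} for all discrete groups. We show that this is false, and for the same reason as in $\mathrm{SL}_2(\mathbb{R})$. Recall that $G$ has the \emph{Howe--Moore property} if all matrix coefficients of unitary representations without non-zero invariant vectors vanish at infinity.

\begin{theorem}\label{theo:main}
Every non-cyclic torsion-free hyperbolic group has an infinite simple torsion quotient which has the Howe--Moore property as a discrete group.
\end{theorem}

\begin{corollary}\label{cor:main}
There is an infinite finitely generated simple group $\Gamma$ with property (T) for which the following hold.

{\bf (i)} $\fE_r(\Gamma)=c_0(\Gamma)$ and $\fE(\Gamma)=\Cee1\oplus c_0(\Gamma)$. Hence $\Gamma^{\fE_r}\cong\Gamma^\fE$ is the one-point compactification, and \eqref{eq:char} fails for $\Gamma$.

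{\bf (ii)} Every ergodic probability-preserving action of $\Gamma$ is mixing.

{\bf (iii)} No infinite $E\subset\Gamma$ is a Sidon set, even in the weak sense that $\mathrm{B}(\Gamma)|_E=\ell^\infty(E)$.
\end{corollary}

The Howe--Moore property was established for simple Lie and algebraic groups in \cite{HM}, and its relation to mixing was studied by Schmidt \cite{Sch}. Cluckers, Cornulier, Louvet, Tessera and Valette \cite[\S3]{CCLTV} showed that an infinite discrete group with this property must be finitely generated, with all proper subgroups finite. Caprace and Thom \cite{CT} recently gave the first non-linear Kazhdan examples, which are non-discrete groups acting on buildings. To our knowledge, no infinite discrete example was known. Nor do we know of an earlier infinite group without infinite Sidon sets; see \cite{Pic,DS} for existence results.

We obtain $\Gamma$ as a limit of hyperbolic groups, following Ol'shanskii \cite{Ols}, whose method Osin and Sonkin \cite{OS} adapted to produce uniformly Kazhdan groups. Forcing a spectral inequality by mapping a randomly labelled expander into a group is an idea of Gromov \cite{Gro}; see also \cite{Sil,AD}. Osajda \cite{Osa} used the local lemma to choose such labellings. Our norm estimates are a form of Powers' averaging argument \cite{Pow}, and our quotients are Dehn fillings \cite{Osin,GM08}.

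The difficulty particular to our problem is that every infinite subset of the limit group has to be controlled, while only finitely many relations are imposed at a time. We meet it in two ways. First, if $x$ is a weak limit of $\pi(g)$ at infinity, we study $xx^*x$ in place of $x$. This reduces matters to averages over sets $KuK$, with $K$ fixed and a single element $u$ going to infinity. Second, we choose each new relation so that it respects the norm estimates for these averages for \emph{all} long $u$ at once.

\subsection{Plan}
Section \ref{sec:eberlein} contains the proof of Theorem \ref{theo:amen} and a positivity criterion for the Howe--Moore property. Section \ref{sec:hyp} deals with a single hyperbolic group. There we estimate the averages over $KuK$, construct labelled Ramanujan graphs, and follow the estimates through a Dehn filling. In Section \ref{sec:limit} we iterate and prove Theorem \ref{theo:main}. Section \ref{sec:examples} gives the group of Corollary \ref{cor:main}, and a short independent example answering a further question from \cite{SS}.

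\subsection{The basic spaces and measures}
We write $\mathrm{B}(G)$ for the space of matrix coefficients of continuous unitary representations, and $\mathrm{B}_r(G)$ for the coefficients of those weakly contained in the left regular representation $\lambda$. Their uniform closures $\fE(G)$ and $\fE_r(G)$ are C*-algebras. By \cite[Cor.\ 2.5]{SS}, $G^{\fE_r}\cong G^\fE$ means precisely that $\fE(G)=\fE_r(G)+\Cee1$.

After \S\ref{ssec:amen} all groups are discrete and all measures are finitely supported. For a measure $\sigma$ and a subgroup $H$ put
\[
\pi(\sigma)=\sum_g\sigma(g)\pi(g),\qquad \rho(\sigma)=\|\lambda(\sigma)\|,\qquad \rho_H(\sigma)=\|\lambda_{G/H}(\sigma)\|,
\]
where $\lambda_{G/H}$ is the representation on $\ell^2(G/H)$. The norm $\rho$ is monotone on positive measures, and $\rho_H\le\rho$ if $H$ is amenable. For an operator $x$ let $\Re x=(x+x^*)/2$.

If $K\subset G$ is finite and non-empty, and $u\in G$, let $\mu_K$ be the uniform probability measure on $K$, and set
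\[
\sigma_{K,u}=\mu_K*\delta_u*\mu_K,\qquad K^\sharp=(K^{-1}K\cup KK^{-1})\setminus\{e\}.
\]
We call $K$ \emph{periodic} if every element of $K^\sharp$ has finite order.

\section{Eberlein compactifications}\label{sec:eberlein}

\subsection{Amenability}\label{ssec:amen}

\begin{proof}[Proof of Theorem \ref{theo:amen}]
Let $M_H$ be the invariant mean on the weakly almost periodic functions on $H$. Its value at $\ip{\tau(\cdot)\xi}{\eta}$ is $\ip{P\xi}{\eta}$, where $P$ projects onto the invariant vectors of $\tau$. As $H$ is non-amenable, Hulanicki's theorem shows that $M_H$ vanishes on $\mathrm{B}_r(H)$. Since $\lambda_G|_H$ is weakly contained in $\lambda_H$, we get $M_H(h|_H)=0$ for all $h\in\fE_r(G)$. This applies to $H=G$ too.

Let $f$ be a coefficient of $\pi$, and write $f=h+c1$ with $h\in\fE_r(G)$. Applying $M_G$ gives $c=0$. Hence $|f|^2\in\fE_r(G)$, and so $M_H(|f|^2|_H)=0$. Suppose that $\xi\ne0$ lies in a finite dimensional $H$-invariant subspace. Then $f=\ip{\pi(\cdot)\xi}{\xi}$ restricts to a non-zero almost periodic function on $H$, so $M_H(|f|^2|_H)>0$. This is a contradiction.

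Taking $H=G$ gives the claim about finite dimensional representations. If $H$ is a proper open subgroup, the orthogonal complement of the $G$-invariant vectors in $\ell^2(G/H)$ contains a non-zero $H$-fixed vector. So $H$ is amenable.
\end{proof}

\subsection{A criterion for the Howe--Moore property}

\begin{proposition}\label{prop:criterion}
Let $\Gamma$ be an infinite torsion group, and let $m_n\to\infty$ and $\varepsilon_n\to0$. Suppose that for each $n$ and each $K\subset\Gamma$ with $|K|=m_n$, all but finitely many $u\in\Gamma$ satisfy
\[
\Re\pi(\sigma_{K,u})\ge-\varepsilon_nI\quad\text{for every unitary representation }\pi.
\]
Then $\Gamma$ has the Howe--Moore property.
\end{proposition}

\begin{proof}
Let $\pi$ have no non-zero invariant vectors. Let $S$ be the set of weak operator cluster points of $\pi(g)$ as $g\to\infty$. It is weakly closed, self-adjoint, and stable under multiplication by $\pi(\Gamma)$ on either side. Hence it is a semigroup. By compactness, it suffices to show that $S=\{0\}$.

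We claim that
\begin{equation}\label{eq:positive}
\Re(xx^*x)\ge0\quad\text{for all }x\in S.
\end{equation}
Fix a unit vector $\xi$, and let $m=m_n$. Choose distinct $k_1,\dots,k_m$ successively, each $\pi(k_i)$ so close to $x$ that the vectors $(\pi(k_i)-x)\xi$ have pairwise inner products of modulus at most $1/m$, and likewise the vectors $(\pi(k_i)-x)^*\xi$. These vectors have norm at most $2$. For $K=\{k_1,\dots,k_m\}$ we obtain
\[
\|\pi(\mu_K)\xi-x\xi\|\le3/\sqrt m,\qquad\|\pi(\mu_K)^*\xi-x^*\xi\|\le3/\sqrt m.
\]
Since $x^*\in S$, there is a non-exceptional $u$ with $|\ip{(\pi(u)-x^*)x\xi}{x^*\xi}|\le1/\sqrt m$. Then $\ip{\pi(\sigma_{K,u})\xi}{\xi}$ is within $7/\sqrt m$ of $\ip{xx^*x\xi}{\xi}$. Letting $n\to\infty$ proves \eqref{eq:positive}.

Now let $x\in S$ and $y=x^*x$. Applying \eqref{eq:positive} to $\pi(g)y$ gives $\Re(\pi(g)y^3)\ge0$ for every $g$. Let $g$ have order $d$, and let $\xi$ lie in the range of $I-\pi(g)$. The numbers $\Re\ip{\pi(g^j)y^3\xi}{\xi}$, $0\le j<d$, are non-negative and sum to $0$. The term $j=0$ therefore vanishes, so $y\xi=0$. As $g$ varies these $\xi$ span a dense subspace, because $\pi$ has no invariant vectors. Thus $y=0$, and $x=0$.
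\end{proof}

\section{Measures on hyperbolic groups}\label{sec:hyp}

We use the standard facts on hyperbolic spaces and groups from \cite{BH,CDP}. Call a group \emph{admissible} if it is non-elementary hyperbolic, has no element of order $2$, and each non-trivial element of finite order has finite centraliser. Non-cyclic torsion-free hyperbolic groups are admissible.

In an admissible group, every non-trivial element has a finite or virtually cyclic, hence amenable, centraliser. An element $h$ of infinite order lies in a maximal virtually cyclic subgroup $E(h)$, which is quasiconvex and almost malnormal. In fact $E(h)\cong\Zee$. Indeed, having no involutions, $E(h)$ maps onto $\Zee$ with finite kernel, and the elements of this kernel have infinite centralisers.

A family $(H_i)$ of subgroups is \emph{almost malnormal} if $H_i\cap g^{-1}H_jg$ is finite unless $i=j$ and $g\in H_i$. We write $B(r)$ for the ball of radius $r$ about $e$ in the word metric.

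\subsection{Shadows}
Let $G$ act on a connected hyperbolic graph $Z$ with base vertex $o$. Write $|g|=d(o,go)$, and let $(x|y)$ be the Gromov product at $o$. We take the constant $\delta$ so large that geodesic triangles are $\delta$-thin, that $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$, and that $d(o,[x,y])\le(x|y)+\delta$. Put
\[
\Sh(u)=\{z\in Z:(z|uo)\ge|u|/2\}.
\]

\begin{lemma}\label{lem:powers}
Let $P\le G$, and let $\Theta\subset Z$ be non-empty and $P$-invariant. Suppose that for $g\in K^\sharp$ and $v=u^{\pm1}$, no $G$-translate of $\Theta$ meets both $\Sh(v)$ and $g\Sh(v)$. Then $\rho_P(\sigma_{K,u})\le2/\sqrt{|K|}$.
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the sets of cosets $yP$ for which $y\Theta$ meets $\Sh(u)$ and $\Sh(u^{-1})$, respectively. Since $(uz|uo)+(z|u^{-1}o)=|u|$, the element $u$ maps the complement of $A'$ into $A$. So for $\tau=\lambda_{G/P}$ we have
\[
\tau(u)=\tau(u)1_{A'}+1_A\tau(u)(I-1_{A'}).
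\]
The sets $kA$, $k\in K$, are pairwise disjoint, as are the sets $k^{-1}A'$. Hence $\tau(\mu_K)1_A$ and $1_{A'}\tau(\mu_K)$ have norm at most $|K|^{-1/2}$, and the estimate follows.
\end{proof}

\begin{lemma}\label{lem:shadow}
Let $|g|\le r$, and let $s$ be a positive integer. Suppose that $g$ moves every vertex at distance $s$ from $o$ by more than $3r+2\delta$. If $|u|\ge2(s+r+2\delta)$, $z\in\Sh(u)$ and $z'\in g\Sh(u)$, then $(z|z')<s+2\delta$. In particular, $\Sh(u)\cap g\Sh(u)=\varnothing$.
\end{lemma}

\begin{proof}
We have $(z'|guo)\ge|u|/2-r$. So if $(z|z')\ge s+2\delta$, then $(uo|guo)\ge s$. Let $\gamma$ and $\gamma'$ be geodesics from $o$ to $uo$ and to $guo$. Then $d(\gamma(s),\gamma'(s))\le\delta$. If $s>r$, thinness of the triangle $(o,go,guo)$ puts $\gamma'(s)$ within $r+\delta$ of $g\gamma(s)$, so $g$ moves $\gamma(s)$ by at most $r+2\delta$. If $s\le r$, it moves $\gamma(s)$ by at most $3r$. Both cases contradict the hypothesis. For the last assertion, note that $(z|z)\ge|u|/2$ for $z\in\Sh(u)$.
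\end{proof}

Now let $G$ be admissible, $Z$ its Cayley graph, and $o=e$. If $g\ne e$ has finite order, then for each $D$ only finitely many $x$ satisfy $|x^{-1}gx|\le D$. So, given $r$, a single $s$ serves in Lemma \ref{lem:shadow} for all such $g\in B(r)$. Taking $P$ and $\Theta$ to be $\{e\}$ in Lemma \ref{lem:powers} gives the following.

\begin{corollary}\label{cor:cofinite}
If $K$ is a periodic subset of an admissible group, then $\rho(\sigma_{K,u})\le2/\sqrt{|K|}$ for all but finitely many $u$.
\end{corollary}

We shall also take $\Theta$ to be the image of a tree $T$. A \emph{$\Lambda$-embedding} is a map $f$ from the vertices of $T$ to $G$ with
\[
\Lambda^{-1}d(\tau,\tau')-\Lambda\le d(f(\tau),f(\tau'))\le\Lambda d(\tau,\tau').
\]

\begin{lemma}\label{lem:tree}
Given an admissible group $G$ and numbers $r,\Lambda$, there is a constant $C$, and for each $\ell$ a constant $R$, with the following property. Let $f$ be a $\Lambda$-embedding, let $g\in B(r)\setminus\{e\}$ have finite order, and let $|u|\ge R$. If $f(T)$ meets both $\Sh(u)$ and $g\Sh(u)$, then there are vertices $\tau_0,\tau,\tau'$ with
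\[
d(gf(\tau_0),f(\tau_0))\le C,\quad d(gf(\tau),f(\tau'))\le C,\quad \ell\le d(\tau_0,\tau)+d(\tau_0,\tau')\le R.
\]
\end{lemma}

\begin{proof}
By the Morse lemma, there is $D$ such that any geodesic joining two points of $f(T)$ lies within $D$ of $f(T)$. Take $s$ as above, and require $R\ge2(s+r+2\delta)$. Let $z\in f(T)\cap\Sh(u)$ and $z'\in f(T)\cap g\Sh(u)$. By Lemma \ref{lem:shadow}, $[z,z']$ passes within $s+3\delta$ of $e$. So some vertex $\tau_0$ has $|f(\tau_0)|\le C_1:=s+3\delta+D$.

Let $\gamma$ be a geodesic from $e$ to $u$, and let $k\le|u|/2$ be an integer. The point $\gamma(k)$ is within $\delta$ of $[e,z]$, and $g\gamma(k)$ is within $\delta$ of $[g,z']$. Compare these geodesics with $[f(\tau_0),z]$ and $[f(\tau_0),z']$. We find vertices $\tau,\tau'$ such that $d(f(\tau),\gamma(k))$ and $d(f(\tau'),g\gamma(k))$ are at most $C_2:=C_1+r+2\delta+D$. The first two inequalities then hold with $C=2C_2$.

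The distances from $f(\tau_0)$ to $f(\tau)$ and to $f(\tau')$ differ from $k$ by at most $C_1+C_2+r$. So we fix $k\ge\Lambda\ell+C_1+C_2+r$, and take $R\ge2\Lambda(k+C_1+C_2+r+\Lambda)$.
\end{proof}

\subsection{Labelled Ramanujan graphs}
Let $p\equiv1\pmod 4$ and $q\equiv1\pmod{4p}$ be primes. We use the following properties of the Lubotzky--Phillips--Sarnak graph $X=X^{p,q}$ and its congruence covers of level $q^k$; see \cite{LPS}, \cite[Ch.\ 7]{Lub}, and also \cite{Gla}.
\begin{itemize}
\item $X$ is connected, $(p+1)$-regular and non-bipartite. It has fewer than $q^3$ vertices, and girth at least $2\log_pq$.
\item Write $X=\Pi\backslash T$, where $T$ is the universal cover and $\Pi$ is the free fundamental group. The congruence subgroups $\Pi^{(k)}$ form a decreasing sequence of normal subgroups of $\Pi$, of $q$-power index, with trivial intersection.
\item Each $\Pi^{(k)}\backslash T$ is Ramanujan: its adjacency eigenvalues other than $\pm(p+1)$ have modulus at most $2\sqrt p$.
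\end{itemize}
A connected cover of $X$ of odd degree is non-bipartite. Hence the least eigenvalue of $\Pi^{(k)}\backslash T$ is at least $-2\sqrt p$.

Orient the edges of $X$, and label each by an element of $G$. An edge traversed backwards carries the inverse label, and $\omega(\gamma)$ denotes the product of the labels along a path $\gamma$. Reading labels from a base vertex of $T$ defines a map $f$ from the vertices of $T$ to $G$, and a homomorphism $\theta:\Pi\to G$ with $f(h\tau)=\theta(h)f(\tau)$. Let $\nu$ be the distribution of the label of a uniformly chosen positively oriented edge.

We call the labelled graph a \emph{$p$-model} of the probability measure $\sigma$ if $\theta$ is injective and $\nu\ge(1-1/p)\sigma$. The \emph{group} of the model is $P=\theta(\Pi)$. A model yields one inequality if its group survives in a quotient, and another if its group is made finite.

\begin{lemma}\label{lem:model}
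Consider a $p$-model of $\sigma$ and a quotient $\bar G$ of $G$. Let $\bar\sigma$ be the image of $\sigma$.

{\bf (i)} If $P$ injects into $\bar G$, then $\rho(\bar\sigma)\le5/\sqrt p$.

{\bf (ii)} If some $\theta(\Pi^{(k)})$ has trivial image in $\bar G$, then $\Re\pi(\bar\sigma)\ge-(3/\sqrt p)I$ for every unitary representation $\pi$ of $\bar G$.
\end{lemma}

\begin{proof}
Push the labels to $\bar G$. Let $V$ and $E$ be the sets of vertices and of positively oriented edges of $X$.

{\bf (i)} Form the covering graph on $V\times\bar G$, in which an edge from $v$ to $v'$ with label $a$ lifts to edges from $(v,g)$ to $(v',ga)$. Its components are trees, so its adjacency operator has norm $2\sqrt p$. Compress this operator to the functions which do not depend on $v$. With $\nu'$ the reflection of $\bar\nu$, we get
\[
\rho(\bar\nu)\le\rho(\bar\nu+\nu')\le2\sqrt p\,|V|/|E|\le4/\sqrt p.
\]
Finally $\bar\sigma\le\frac54\bar\nu$, since $p\ge5$.

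{\bf (ii)} The map $f$ descends to a map $\bar f$ from the vertices of $Y=\Pi^{(k)}\backslash T$ to $\bar G$. For a unit vector $\xi$ put $\xi_y=\pi(\bar f(y))\xi$. The bound on the least eigenvalue of $Y$ gives
\[
(p+1)|Y|\,\Re\ip{\pi(\bar\nu)\xi}{\xi}=\sum_y\sum_{y'\sim y}\ip{\xi_{y'}}{\xi_y}\ge-2\sqrt p\,|Y|.
\]
It remains to note that $\|\sigma-\nu\|_1\le2/p\le1/\sqrt p$.
\end{proof}

\subsection{Existence of models}
The essential feature of the next theorem is that $R(\sigma_i,p_i)$ does not depend on the other members of the family, on $\fH$, or on the sizes of the graphs.

\begin{theorem}\label{theo:label}
Fix an admissible group $G$, a finite generating set, and $r\ge0$. To each probability measure $\sigma$ and prime $p\equiv1\pmod4$ one can assign a number $R(\sigma,p)$ so that the following holds.

Let $\fH$ be a finite, possibly empty, almost malnormal family of infinite quasiconvex subgroups. Let $(\sigma_i,p_i)_{i\in I}$ be a finite family with
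\[
\rho(\sigma_i)\le p_i^{-100}\quad\text{and}\quad\rho_H(\sigma_i)\le p_i^{-100}\qquad(i\in I,\ H\in\fH).
\]
Then there are $p_i$-models of the $\sigma_i$ whose groups $P_i$ have these properties.

{\bf (i)} The $P_i$ and the members of $\fH$ together form an almost malnormal family of quasiconvex subgroups.

{\bf (ii)} If $K$ is periodic, $K^\sharp\subset B(r)$ and $|u|\ge R(\sigma_i,p_i)$, then $\rho_{P_i}(\sigma_{K,u})\le2/\sqrt{|K|}$.
\end{theorem}

\begin{proof}
Let $q\equiv1\pmod{4\prod p_i}$ be a prime, to be taken large at the end. Take disjoint graphs $X_i\cong X^{p_i,q}$. Label their edges independently, those of $X_i$ with law $\sigma_i$. We write $T_i,\Pi_i,f_i,\theta_i,\nu_i$ for the associated objects, and $P_i=\theta_i(\Pi_i)$.

\smallskip
\emph{Step 1: two probability estimates.} Paths are non-backtracking, and may have length $0$. A path $\gamma$ in $X_i$ has \emph{weight} $w(\gamma)=p_i^{|\gamma|}$, and is \emph{short} if $w(\gamma)<q$. By the girth bound, a short path is simple and the union of two short paths contains no cycle. So two short paths which meet do so in a single subpath.

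Let $\gamma$ be short, let $a,b\in G$, and let $H$ be amenable or a member of $\fH$. Then
\begin{equation}\label{eq:coset}
\Prob(\omega(\gamma)\in aHb)\le w(\gamma)^{-100}.
\end{equation}
Indeed, this probability is a matrix entry of a product of $|\gamma|$ operators, each equal to $\lambda_{G/H}(\sigma_i)$ or its adjoint.

For short paths $\gamma,\gamma'$ and $a,b\in G$, the \emph{coincidence} $(\gamma,\gamma',a,b)$ is the event
\begin{equation}\label{eq:coin}
\omega(\gamma')=a\,\omega(\gamma)\,b,
\end{equation}
with one proviso. If $\gamma$ and $\gamma'$ traverse a common edge in the same direction, we also require $\omega(\beta')\ne a\,\omega(\beta)$. Here $\beta$ and $\beta'$ are the parts of $\gamma$ and $\gamma'$ which precede their common subpath. We claim that
\begin{equation}\label{eq:coinprob}
\Prob(\gamma,\gamma',a,b)\le\bigl(w(\gamma)w(\gamma')\bigr)^{-10}.
\end{equation}

Split the edges of $\gamma\cup\gamma'$ into at most five subpaths: the common subpath $\alpha$, and the parts of each path before and after it. If there is no common edge, use just $\gamma$ and $\gamma'$. The heaviest piece has weight at least $(w(\gamma)w(\gamma'))^{1/10}$. Condition on all labels outside this piece. By \eqref{eq:coset}, it suffices to confine the label $x$ of the piece to a coset of an amenable subgroup. There are three cases.
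\begin{itemize}
\item If the piece is not $\alpha$, then \eqref{eq:coin} determines $x$.
\item If it is $\alpha$, traversed in the same direction, then \eqref{eq:coin} reads $x^{-1}zx=z'$ with $z,z'$ fixed. Here $z=\omega(\beta')^{-1}a\,\omega(\beta)$, which the proviso requires to be non-trivial. So $x$ lies in a fixed coset of the centraliser of $z$.
\item If it is $\alpha$, traversed in opposite directions, then \eqref{eq:coin} reads $xzx=z'$, that is, $(xz)^2=z'z$. If $z'z\ne e$, then $xz$ lies in the centraliser of $z'z$. If $z'z=e$, then $xz=e$, as $G$ has no involutions.
\end{itemize}
This proves \eqref{eq:coinprob}.

\smallskip
\emph{Step 2: the events to be avoided.} We use the local lemma in the following form. Suppose that each event $A$ of a finite family is determined by the labels on a non-empty set $E(A)$ of edges. Suppose that numbers $t_{\mathsf e}>1$ satisfy
\begin{equation}\label{eq:lll}
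\sum_{A:\,\mathsf e\in E(A)}x_A\le1-\frac1{t_{\mathsf e}}\quad\text{for each edge }\mathsf e,\qquad\text{where }x_A=\Prob(A)\prod_{\mathsf f\in E(A)}t_{\mathsf f}.
\end{equation}
Then some labelling avoids all the events. Indeed, the product of $1-x_{A'}$ over the events $A'$ sharing an edge with $A$ is at least $\prod_{\mathsf e\in E(A)}t_{\mathsf e}^{-1}$, so \cite[Lem.\ 5.1.1]{AS} applies.

Put $\kappa_i=\min\{\sigma_i(g)^2/p_i^2:\sigma_i(g)>0\}$. On the edges of $X_i$ let $t_{\mathsf e}=\exp\kappa_i\le2$, and set $\eta_i=(1-\exp(-\kappa_i))/3$. Choose $c>0$, depending only on $G$ and its generators, with $|B(cn)|\le2^n$ for all $n\ge 0$. In the following list all paths are short.
\begin{itemize}
\item[(A1)] $|\omega(\gamma)|\le c|\gamma|$, where $\gamma$ lies in $X_i$ and $|\gamma|\ge\ell_i$.
\item[(A2)] The coincidence $(\gamma,\gamma',a,b)$, where $\gamma,\gamma'$ have a common vertex in $X_i$, $|\gamma|+|\gamma'|\ge\ell_i'$ and $a,b\in B(C_i)$.
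\item[(A3)] The coincidence $(\gamma,\gamma',a,b)$, where $\gamma,\gamma'$ have no common vertex, $w(\gamma)w(\gamma')\ge\sqrt q$ and $a,b\in B(C)$.
\item[(A4)] $\omega(\gamma)\in aHb$, where $w(\gamma)\ge\sqrt q$, $H\in\fH$ and $a,b\in B(C)$.
\item[(A5)] The inequality $\nu_i\ge(1-1/p_i)\sigma_i$ fails.
\end{itemize}
We now choose the constants, and bound the sum in \eqref{eq:lll} for an edge $\mathsf e$ of $X_i$.

At most $2np_i^n$ paths of length $n$ contain $\mathsf e$. By \eqref{eq:coset}, the events (A1) contribute at most $\sum_{n\ge\ell_i}2n\,4^np_i^{-99n}$. Choose $\ell_i\ge1$ to make this at most $\eta_i$.

If the events (A1) are avoided, every short path in $X_i$ satisfies
\[
c(|\gamma|-\ell_i)\le|\omega(\gamma)|\le|\gamma|\max\{|g|:\sigma_i(g)>0\}.
\]
By the local-to-global principle for quasi-geodesics \cite[Ch.\ 3]{CDP}, there is then a constant $\Lambda_i$, independent of $q$, such that $f_i$ is a $\Lambda_i$-embedding once $q$ is large.

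Let $C_i$ be at least the constant of Lemma \ref{lem:tree} for $r$ and $\Lambda_i$. Let it also bound the Hausdorff distance between any two $\Lambda_i$-embedded lines with the same ends.

The number of pairs of paths in $X_i$ which meet, have total length $n$, and contain $\mathsf e$ in their union, is at most $8(n+1)^4p_i^n$. By \eqref{eq:coinprob}, the events (A2) contribute at most
\[
8|B(C_i)|^2\sum_{n\ge\ell_i'}(n+1)^4\,2^np_i^{-9n}.
\]
Choose $\ell_i'\ge1$ to make this at most $\eta_i$. Define $R(\sigma_i,p_i)$ to be the constant $R$ of Lemma \ref{lem:tree} for $r$, $\Lambda_i$ and $\ell_i'$. All choices so far depend only on $G$, its generators, $r$, $\sigma_i$ and $p_i$.

Next let $\Lambda=\max\Lambda_i$. Choose $C$ to bound the Hausdorff distance between any two $\Lambda$-embedded lines with the same ends. Require also that such a line lies within $C$ of a coset $gH$, $H\in\fH$, whenever both its ends are limit points of $gH$. This is possible as the members of $\fH$ are quasiconvex.

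The remaining contributions tend to $0$ as $q\to\infty$. For (A3), fix the graphs and the lengths of the two paths, which can be done in $O(\log^2q)$ ways, and put $W=w(\gamma)w(\gamma')\ge\sqrt q$. There are $O(q^3W\log q)$ such pairs containing $\mathsf e$, and each of their events has $x_A\le W^{-9}$. The total is $O(q^{-1}\log^3q)$. For (A4), the same count for a single path, with \eqref{eq:coset}, gives $O(q^{-49}\log^2q)$. For (A5), let $N_i$ be the number of edges of $X_i$, which tends to infinity with $q$. Hoeffding's inequality gives $\Prob(A)=O(\exp(-2\kappa_iN_i))$, so $x_A=O(\exp(-\kappa_iN_i))$.

Thus \eqref{eq:lll} holds for large $q$. Fix a labelling which avoids (A1)--(A5).

\smallskip
\emph{Step 3: the conclusions.} As $f_i$ is a $\Lambda_i$-embedding, $\theta_i$ is injective and $P_i$ is quasiconvex. Since (A5) is avoided, we have a $p_i$-model of $\sigma_i$. We shall use the following observation twice.

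\smallskip
$(*)$ \emph{Let $[\tau_0,\tau_1]\subset T_i$ and $[\tau_0',\tau_1']\subset T_j$ project to short paths $\gamma,\gamma'$. Suppose that $d(gf_i(\tau_k),f_j(\tau_k'))\le C'$ for $k=0,1$, where $i\ne j$ or $g\notin P_i$. Then a coincidence $(\gamma,\gamma',a,b)$ occurs with $a,b\in B(C')$.}

\smallskip
To see this, define $a,b$ by $gf_i(\tau_0)=f_j(\tau_0')a$ and $gf_i(\tau_1)b=f_j(\tau_1')$. Then \eqref{eq:coin} holds. If the proviso failed, we would have $i=j$ and $gf_i(\tau)=f_i(\tau')$ for two vertices $\tau,\tau'$ with the same projection. This would give $g\in P_i$.

{\bf (i)} Suppose that $P_i\cap g^{-1}P_jg$ contains an element $h\ne e$, where $i\ne j$ or $g\notin P_i$. Let $L\subset T_i$ and $L'\subset T_j$ be the axes of $h$ and $ghg^{-1}$. Then $gf_i(L)$ and $f_j(L')$ have the same ends. For each vertex $\tau\in L$ choose $\tau'\in L'$ with $f_j(\tau')$ within $C$ of $gf_i(\tau)$, and within $C_i$ if $i=j$.

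Fix $\tau_0\in L$, and move $\tau$ away from it one edge at a time. At each step $\tau'$ moves a distance bounded independently of $q$. So the product of the weights of $[\tau_0,\tau]$ and $[\tau_0',\tau']$ changes by a bounded factor. When this product first reaches $\sqrt q$, it is less than $q$, provided $q$ is large. Both paths are then short, and if they lie in the same tree their total length is at least $\ell_i'$. By $(*)$, an event (A2) or (A3) occurs, which is a contradiction.

Suppose next that $P_i\cap gHg^{-1}$ is non-trivial for some $H\in\fH$. Then the image of an axis in $T_i$ lies in $gHB(C)$. Every segment of this axis has its label in $B(C)HB(C)$, so an event (A4) occurs. This is again a contradiction.

{\bf (ii)} We apply Lemma \ref{lem:powers} with $\Theta=f_i(T_i)$. Suppose that $y\Theta$ meets $\Sh(v)$ and $g\Sh(v)$, where $g\in K^\sharp$ and $v=u^{\pm1}$. Lemma \ref{lem:tree}, applied to $yf_i$, gives segments $[\tau_0,\tau]$ and $[\tau_0,\tau']$ of total length between $\ell_i'$ and $R(\sigma_i,p_i)$. For large $q$ their projections are short, and they have a common vertex. The element $y^{-1}gy$ is non-trivial and of finite order, so it does not lie in the free group $P_i$. By $(*)$ an event (A2) occurs, a contradiction.
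\end{proof}

\subsection{Dehn fillings}
Let $G$ be hyperbolic, and let $\fR$ be a finite almost malnormal family of proper infinite quasiconvex subgroups. Then $G$ is hyperbolic relative to $\fR$ \cite[Theo.\ 7.11]{Bow}. A \emph{filling} is a quotient $\bar G=G/N$, where $N$ is the normal closure of chosen normal subgroups $N_H$ of the groups $H\in\fR$. The choice $N_H=\{e\}$ is allowed. A statement holds for \emph{long} fillings if it holds whenever all the $N_H$ miss a certain finite subset of $G\setminus\{e\}$. We need two results.

\smallskip
{\bf (D1)} \cite[Theo.\ 1.1]{Osin}. For long fillings, each $H/N_H$ embeds in $\bar G$, and $\bar G$ is hyperbolic relative to these subgroups. Moreover, any prescribed finite subset of $G$ injects into $\bar G$. If all the $H/N_H$ are finite, it follows that $\bar G$ is hyperbolic.

\smallskip
{\bf (D2)} \cite[Prop.\ 2.3]{AGM}, \cite[Theo.\ 2.19]{GM18}. Let $Z$ be the cusped graph of $(G,\fR)$, as in \cite{GM08}. For long fillings, $\bar Z=N\backslash Z$ is the cusped graph of the filled pair, up to loops and multiple edges. It is $\delta$-hyperbolic for a constant $\delta$ \emph{independent of the filling}.

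\smallskip
The cusped graph is connected and locally finite, and $G$ acts freely on its vertices. The \emph{depth} of a vertex is its distance from the base orbit $Go$. The components of the subgraph of positive depth are the \emph{horoballs}. Their stabilisers are the conjugates of the members of $\fR$. The same applies to $\bar Z$, with the groups $H/N_H$.

\begin{proposition}\label{prop:fill}
Let $G$ be admissible, and let $\fR$ be as above, with torsion-free members. Let $\fK$ be a finite family of periodic sets. There is a finite set $F_1\subset G$ such that the following hold for all long fillings in which every $H/N_H$ is finite of odd order.

{\bf (i)} $\bar G$ is admissible, provided that it is non-elementary.

{\bf (ii)} If $K\in\fK$ and $\bar u\in\bar G\setminus\bar F_1$, then $\rho(\sigma_{\bar K,\bar u})\le2/\sqrt{|K|}$.
\end{proposition}

\begin{proof}
In this proof $|\cdot|$ is measured in $Z$ and $\bar Z$. There are constants $D_0$ and $D_1\ge3D_0$, depending only on $\delta$, with two properties. Every finite group of automorphisms of a $\delta$-hyperbolic graph has a vertex which all its elements move by at most $D_0$. An automorphism which moves two vertices by at most $D_0$ moves each vertex of a geodesic between them by at most $D_1$.

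Choose $r\ge D_1$ with $|g|\le r$ for all $g\in K^\sharp$ and $K\in\fK$. Put $D=3r+2\delta$. Let $\fT$ be the finite set of non-trivial elements of finite order in $G$ with $|g|\le r$.

For $g\in\fT$, only finitely many vertices of $Z$ are moved at most $D$ by $g$. Indeed, if such a vertex had depth greater than $D$, then $g$ would stabilise its horoball, whereas horoball stabilisers are torsion-free. So the vertex lies within $D$ of some $ho$, and $|h^{-1}gh|\le3D$. Since $g$ has finite centraliser, this leaves finitely many $h$.

Choose an integer $s\ge1$ exceeding the distance from $o$ to all these vertices, for all $g\in\fT$. Consider fillings which are injective on $\{g:|g|\le2s+D\}$. They have the following two properties.

{\bf (a)} \emph{If $g\in\fT$, then $\bar g$ moves each vertex at distance $s$ from $\bar o$ by more than $D$.} Otherwise, lift the vertex to $x\in Z$ with $d(o,x)=s$. For some $n\in N$ we have $d(x,ngx)\le D$. Then $|ng|\le2s+D$, so $ng=g$ by injectivity. This contradicts the choice of $s$.

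{\bf (b)} \emph{If a finite subgroup $L$ of $\bar G$ moves $\bar o$ by at most $D_1$, then $L$ is the isomorphic image of a subgroup of $G$ contained in $\fT\cup\{e\}$.} Indeed, the elements of $L$ have lifts of length at most $r$. These lifts are closed under multiplication, by injectivity on the elements of length at most $2r$.

Let $F_1=\{u:|u|<2(s+r+2\delta)\}$. Then (ii) follows from (a) and Lemmas \ref{lem:shadow} and \ref{lem:powers}, applied to $\bar Z$ with $P$ trivial and $\Theta=\{\bar o\}$.

We turn to (i). The group $\bar G$ is hyperbolic by (D1). An involution of $\bar G$ moves some vertex by at most $D_0$. If this vertex has depth greater than $D_0$, the involution stabilises a horoball, which is impossible as the stabilisers have odd order. Otherwise a conjugate of it moves $\bar o$ by at most $3D_0$, and (b) gives an involution of $G$. So $\bar G$ has no involutions.

Finally, suppose that a non-trivial finite cyclic subgroup $L$ has infinite centraliser. Let $x$ be a vertex which $L$ moves by at most $D_0$. For $z$ in the centraliser, $L$ moves $zx$ by at most $D_0$ as well. Horoball stabilisers in $\bar G$ are finite, and the action is proper. So we can choose $z$ with $d(x,zx)\ge2s$ and with $x,zx$ not in a common horoball. A geodesic from $x$ to $zx$ then contains a vertex $h\bar o$ of depth $0$, and another vertex at distance $s$ from it. The group $L$ moves both by at most $D_1\le D$. Applying (b) to $h^{-1}Lh$ now contradicts (a).
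\end{proof}

\section{Construction of the group}\label{sec:limit}

\subsection{The inductive step}
Fix an increasing sequence of primes $p_n\equiv1\pmod4$. Choose primes $p_n'\equiv1\pmod 4$, and then a strictly increasing sequence of integers $m_n$, such that
\begin{equation}\label{eq:constants}
5/\sqrt{p_n'}\le p_n^{-100},\qquad 2/\sqrt{m_n}\le(p_n')^{-100}.
\end{equation}
In any group, a pair $(K,u)$ with $|K|=m_n$ is called
\begin{itemize}
\item \emph{very small} if $\rho(\sigma_{K,u})\le2/\sqrt{m_n}$;
\item \emph{small} if $\rho(\sigma_{K,u})\le p_n^{-100}$;
\item \emph{settled} if $\Re\pi(\sigma_{K,u})\ge-(3/\sqrt{p_n})I$ for all unitary representations $\pi$.
\end{itemize}
Very small pairs are small. A settled pair remains settled in any quotient into which $K$ injects.

A \emph{system} is a finite family $\fK$ of periodic sets, with cardinalities among the $m_n$, together with finite sets $\Omega_K\subset G$ for $K\in\fK$. We require that $(K,u)$ be small or settled whenever $u\notin\Omega_K$.

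The next proposition shows that pairs can be settled without enlarging the exceptional sets $\Omega_K$. A very small pair may become merely small in the quotient. If so, it is settled at the following step, so the losses do not accumulate.

\begin{proposition}\label{prop:step}
Let $(\fK,(\Omega_K))$ be a system in an admissible group $G$. Let $h\in G$, and let $F\subset G$ be a finite set containing each $K\in\fK$. Then $G$ has an admissible quotient $\bar G$ such that

{\bf (i)} $F$ injects into $\bar G$, and $\bar h$ has finite order;

{\bf (ii)} $(\bar K,\bar u)$ is settled for all $K\in\fK$ and $u\in F\setminus\Omega_K$; and

{\bf (iii)} the sets $\bar K$ and $\bar\Omega_K$ form a system in $\bar G$.
\end{proposition}

\begin{proof}
All pairs below have $K\in\fK$, and $n$ is determined by $|K|=m_n$. Fix $r$ with $K^\sharp\subset B(r)$ for all $K\in\fK$.

Let $I_1$ be the set of unsettled pairs $(K,u)$ with $u\notin\Omega_K$, for which either $u\in F$ or $(K,u)$ is not very small. This set is finite by Corollary \ref{cor:cofinite}, and its members are small. Let $R_0$ be the largest of the numbers $R(\sigma_{K,u},p_n)$ for $(K,u)\in I_1$, or $0$ if $I_1$ is empty. Let $I_2$ be the finite set of very small pairs with $|u|\le R_0$.

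Let $\fH=\{E(h)\}$ if $h$ has infinite order, and $\fH=\varnothing$ otherwise. By Kesten's theorem, there is a probability measure $\sigma_0$ with $\rho(\sigma_0)\le5^{-100}$. Apply Theorem \ref{theo:label} to $\fH$ and the family consisting of
\[
(\sigma_0,5),\qquad(\sigma_{K,u},p_n)\text{ for }(K,u)\in I_1,\qquad(\sigma_{K,u},p_n')\text{ for }(K,u)\in I_2.
\]
A pair in $I_1\cap I_2$ receives two separate models. The hypotheses hold by \eqref{eq:constants} and the amenability of $E(h)$.

Let $\fR$ consist of $\fH$ and the groups of the models indexed by $I_1$. If $\fR$ is empty, we may take $\bar G=G$, so assume that it is not. Its members are torsion-free, and they are proper because they meet the group of the model of $\sigma_0$ trivially. Let $F_1$ be the finite set given for $\fR$ and $\fK$ by Proposition \ref{prop:fill}.

Let $I_3$ be the finite set of very small pairs with $u\in F_1$ and $|u|>R_0$. For these pairs,
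\[
\rho_H(\sigma_{K,u})\le2/\sqrt{m_n}\le(p_n')^{-100}\quad\text{for all }H\in\fR.
\]
This follows from Theorem \ref{theo:label} (ii) and the choice of $R_0$, or from amenability when $H=E(h)$. We may therefore apply Theorem \ref{theo:label} a second time, with $\fR$ in place of $\fH$. It gives $p_n'$-models of $\sigma_{K,u}$ for $(K,u)\in I_3$.

Now we fill $\fR$. In the group of a model indexed by $I_1$, take the kernel $\theta(\Pi^{(k)})$. In $E(h)\cong\Zee$, take the kernel $3^k\Zee$. These kernels have finite odd index, and the filling is as long as we wish when $k$ is large.

Let $W$ be the group of the model of $\sigma_0$, or of a model indexed by $I_2$ or $I_3$. Then $\fR\cup\{W\}$ is an almost malnormal family of quasiconvex subgroups. Our quotient is also a filling of this family, with $N_W=\{e\}$. By (D1), we can take $k$ so large that $F$ and each of the finitely many groups $W$ inject into $\bar G$, and that Proposition \ref{prop:fill} applies.

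The group $\bar G$ contains a non-abelian free group, so it is admissible. Statement (i) is clear. By Lemma \ref{lem:model} (ii), the pairs in $I_1$ become settled, which gives (ii).

For (iii), let $\bar u\notin\bar\Omega_K$. If $\bar u\notin\bar F_1$, then $(\bar K,\bar u)$ is very small by Proposition \ref{prop:fill}. Otherwise $\bar u$ has a lift $u\in F_1\setminus\Omega_K$. If $(K,u)$ is settled or lies in $I_1$, then $(\bar K,\bar u)$ is settled. In the remaining case $(K,u)$ is very small, and so lies in $I_2$ or $I_3$. Lemma \ref{lem:model} (i) and \eqref{eq:constants} then give
\[
\rho(\sigma_{\bar K,\bar u})\le5/\sqrt{p_n'}\le p_n^{-100}.
\]
Thus $(\bar K,\bar u)$ is small.
\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $G_0$ be the given group. Fix a finite generating set, and enumerate $G_0$ as $h_0,h_1,\dots$. We construct admissible groups and surjections $G_0\to G_1\to\cdots$. Let $F_j$ now denote the ball of radius $j$ in $G_j$ for the images of the generators. Let $\fK_j$ be the family of all periodic subsets of $F_j$ whose cardinality is one of the $m_n$.

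Suppose that $G_j$ has been constructed, with sets $\Omega_K$ which make $\fK_j$ a system. For $j=0$ there is nothing to choose, since $\fK_0$ is empty. Apply Proposition \ref{prop:step}, with $F=F_j$ and $h$ the image of $h_j$, to obtain $G_{j+1}$. A member of $\fK_{j+1}$ which is the image of $K\in\fK_j$ is assigned the image of $\Omega_K$. Every other member is assigned the finite exceptional set provided by Corollary \ref{cor:cofinite}. This makes $\fK_{j+1}$ a system.

Let $\Gamma$ be the direct limit. It is a torsion quotient of $G_0$. Each $F_j$ injects into $\Gamma$, and $|F_j|>j$, so $\Gamma$ is infinite.

Let $K\subset\Gamma$ have $m_n$ elements. For some $j$ it is the bijective image of a set $K_j\in\fK_j$, because the finitely many elements of $K^\sharp$ acquire finite order at a finite stage. Let $\Omega\subset\Gamma$ be the image of $\Omega_{K_j}$, and let $u\notin\Omega$. For large $j'\ge j$, the element $u$ has a lift in $F_{j'}$. This lift is outside the exceptional set of the image of $K_j$. By Proposition \ref{prop:step} (ii), the corresponding pair is settled in $G_{j'+1}$. Hence $(K,u)$ is settled in $\Gamma$.

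Proposition \ref{prop:criterion}, with $\varepsilon_n=3/\sqrt{p_n}$, now shows that $\Gamma$ has the Howe--Moore property.

It remains to prove simplicity. If $H$ is a proper subgroup, the complement of the invariant vectors in $\ell^2(\Gamma/H)$ contains a non-zero $H$-fixed vector. The associated coefficient vanishes at infinity, so $H$ is finite. Thus a proper normal subgroup is finite. Its centraliser has finite index, so is infinite, and therefore equals $\Gamma$. As $\Gamma$ is finitely generated, a central element of $\Gamma$ lifts to a central element of some $G_j$. Admissible groups have trivial centre, so $\Gamma$ is simple.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A Kazhdan group}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply Theorem \ref{theo:main} to a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. This lattice is hyperbolic and has property (T) \cite{BHV}. The resulting infinite group $\Gamma$ has property (T), and so is non-amenable.

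Splitting off the invariant vectors of a representation gives $\mathrm{B}(\Gamma)\subset\Cee1\oplus c_0(\Gamma)$. The space $\mathrm{B}_r(\Gamma)$ contains all finitely supported functions, and $1\notin\fE_r(\Gamma)$ by \cite[Theo.\ 3.13]{SS}. This proves (i). For (ii), apply the Howe--Moore property to the Koopman representation on the functions of mean zero. For (iii), observe that every element of $\mathrm{B}(\Gamma)$ has a limit at infinity.
\end{proof}

\subsection{The integers}
For the group $\Gamma$ above, the one-point compactification leaves no room for interesting factors. The integers behave differently. In \cite[\S3.4]{SS} it is asked whether every semigroup factor of $G^\fE$ can be realised as a weakly closed semigroup of Hilbert space contractions. Ben Yaacov, Ibarluc\'{\i}a and Tsankov \cite{BIT} discuss this question, and answer it positively for pro-oligomorphic groups. The answer is negative for $\Zee$, even for involutive factors.

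\begin{example}
Let $\mu$ be the Riesz product $\prod_{n\ge1}(1+\cos4^nt)$, and let $\pi(k)$ be multiplication by $e^{ikt}$ on $L^2(\mu)$. For each $k$ we have $\hat\mu(4^n+k)=\frac12\hat\mu(k)$ when $n$ is large. So $\pi(4^n)\to\frac12I$ weakly.

In the weak closure $\Zee^\pi$ of $\pi(\Zee)$, the elements of norm at most $\frac14$ form a closed self-adjoint ideal. Collapse this ideal to a point $z$. The result is an involutive compact semitopological semigroup $S$, which is a factor of $\Zee^\fE$. The class $y$ of $\frac12I$ satisfies $y\ne z$ and $y^2=yz=z^2=z$.

Suppose that $S$ were realised by contractions on a Hilbert space. In a group of contractions the inverse is the adjoint, so $S$ would be a commutative self-adjoint set of operators. Then $y-z$ would be a normal operator with square zero. This would force $y=z$, a contradiction.
\end{example}

\end{document}
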